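# Sharp norms of Radon transforms on flats: the conjectures of Baernstein–Loss and Rubin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $L^p\to L^q$ norm of the Radon transform from $j$-flats to $k$-flats in $\mathbb R^n$, together with all nonnegative extremizers, for all $0\le j<k<n$ and all admissible exponents. For $j=0$ this proves the 1997 conjecture of Baernstein and Loss on the norm of the $k$-plane transform. At the endpoint exponent it proves an inequality conjectured by Rubin. Both follow from a sharp affine invariant inequality for marginals, which we prove by a maximum principle on the space of positive definite matrices.

## 1. Introduction

Let $G(n,k)$ be the Grassmannian of $k$-dimensional linear subspaces of $\mathbb R^n$, and let $G(L,j)$ be the set of $j$-dimensional subspaces of $L$. Both carry their Haar probability measures. The space $A(n,k)$ of $k$-flats $E=L+y$, $y\in L^\perp$, carries the invariant measure $dE=dy\,dL$. We write $|E|=|y|$. For $0\le j<k<n$ and a function $f$ on $A(n,j)$, put

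$$R_{j,k}f(L+y)=\int_{G(L,j)}\int_{L\cap U^\perp}f(U+y+z)\,dz\,dU .$$

The operator $T=R_{0,k}$ is the $k$-plane transform. It is the X-ray transform for $k=1$ and the classical Radon transform for $k=n-1$. The compact analogue is $\mathcal F_{j,k}\varphi(L)=\int_{G(L,j)}\varphi(U)\,dU$.

These operators govern intersections of random flats. Up to a constant, the adjoint of $R_{j,k}$ sends the density of a random $k$-flat to the density of its intersection with an invariantly distributed $(n-k+j)$-flat. It also underlies the linear–affine Blaschke–Petkantschin formula of Dare, Kiderlen and Thäle [4]: up to a constant and powers of the distance to the origin, their weight $J_H$ is this adjoint applied to a rotation invariant density. For general densities, the basic quantitative problem is to find the norm of $R_{j,k}$.

We parametrize the exponents by a real number $\nu\ge1$:

$$N=n+\nu,\qquad p=\frac{N}{k+\nu},\qquad q=\frac{N}{j+\nu}.\tag{1}$$

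Apart from the trivial pair $p=q=1$, there are no other $L^p\to L^q$ bounds. Scaling forces the form (1), and testing on the $j$-flats lying close to a fixed $k$-flat forces $(k+1)/q\ge (j+1)/p$, that is, $\nu\ge1$.

### Previous results

For $j=0$ the range is $1<q\le n+1$. Boundedness in this range is due to Christ [2], after work of Oberlin–Stein, Drury and others. Baernstein and Loss [1] conjectured that $(1+|x|^2)^{-(n-k)/(2(p-1))}$ is always an extremizer. The following cases were known:

- $q=2$, by reduction to Lieb's sharp Hardy–Littlewood–Sobolev inequality [1];
- $k=2$ and integer $q$ [1];
- $q=n+1$, by Christ [3] for $k=n-1$ and Drouot [5] for all $k$, with uniqueness of extremizers by Christ [3] and Flock [7].

Flock [8] proved that extremizers exist for integer $q$, and that they are smooth if $1/(p-1)$ is also an integer. Their identification remained open.

For $j\ge1$, estimates without sharp constants are due to Drury [6]. Rubin [15, Conjecture 2.4] conjectured the value of the norm for $\nu=1$. His conjecture is equivalent to the inequality in Theorem 2 below. The case $j=1$ of that inequality, and by duality the case $k=n-1$, follow from [5].

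### Results

Let $\omega_s=2\pi^{s/2}/\Gamma(s/2)$ for real $s>0$, and set

$$C=C(n,j,k,\nu)=\bigl(\omega_{k+\nu}^{\,n-j}\;\omega_{j+\nu}^{\,k-n}\;\omega_{n+\nu}^{\,j-k}\bigr)^{1/(n+\nu)} .$$

Let $\mathcal P_n$ be the set of positive definite symmetric $n\times n$ matrices of determinant one. For a positive definite $S$ and a subspace $V$, let $D_V(S)$ be the determinant of the quadratic form $S$ restricted to $V$.

For $x\in\mathbb R^n$ put $\tilde x=(1,x)\in\mathbb R\oplus\mathbb R^n$. For a flat $E$ put $\tilde E=\operatorname{span}\{\tilde x:x\in E\}$ and

$$\gamma_S(E)=(1+|E|^2)\,D_{\tilde E}(S),\qquad S\in\mathcal P_{n+1}.$$

For a point, $\gamma_S(x)=\langle S\tilde x,\tilde x\rangle$. Functions equal almost everywhere are identified.

**Theorem 1.** *Let $0\le j<k<n$ and $\nu\ge1$, and let $p,q$ be given by (1). Then*

$$\|R_{j,k}f\|_{L^q(A(n,k))}\le C\,\|f\|_{L^p(A(n,j))}.$$

*A nonzero $f\ge0$ in $L^p$ gives equality if and only if*

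$$f(E)=\begin{cases}c\,\bigl(t+\operatorname{dist}(x_0,E)^2\bigr)^{-(k+\nu)/2}&\text{for }\nu>1,\\[2pt] c\,\gamma_S(E)^{-(k+1)/2}&\text{for }\nu=1,\end{cases}$$

*with $c,t>0$, $x_0\in\mathbb R^n$ and $S\in\mathcal P_{n+1}$.*

Since $k+\nu=(n-k)/(p-1)$, the case $j=0$ is the Baernstein–Loss conjecture. The case $\nu=1$ gives Rubin's constant. For $j\ge1$, the extremizers proposed in [15] need an additional Jacobian factor, which is contained in $\gamma_S$.

**Theorem 2.** *For $1\le j<k<n$,*

$$\|\mathcal F_{j,k}\varphi\|_{L^{n/j}(G(n,k))}\le\|\varphi\|_{L^{n/k}(G(n,j))}.$$

*A nonzero $\varphi\ge0$ in $L^{n/k}$ gives equality if and only if $\varphi(U)=c\,D_U(S)^{-k/2}$ with $c>0$ and $S\in\mathcal P_n$.*

Both theorems are deduced from a stronger form of the Baernstein–Loss conjecture. Write $T_Lh(y)=Th(L+y)$ for the marginal of $h$ on $L^\perp$.

**Theorem 3.** *Let $j=0$, $1\le k<n$ and $\nu\ge1$, and let $N,p,q$ be given by (1). Then*

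$$\|Th\|_*:=\Bigl(\int_{G(n,k)}\|T_Lh\|_{L^q(L^\perp)}^{N}\,dL\Bigr)^{1/N}\le C\,\|h\|_{L^p(\mathbb R^n)}.$$

*A nonzero $h\ge0$ in $L^p$ gives equality if and only if $h=c\,\gamma_S^{-(k+\nu)/2}$ with $c>0$ and $S\in\mathcal P_{n+1}$.*

For $\nu=1$ this is the endpoint theorem of [3, 5, 7]. For $k=1$, $q=2$ it is a case of the affine Hardy–Littlewood–Sobolev inequality of Haddad and Ludwig [11]. We do not address the separate conjecture in [1] on monotonicity under symmetric rearrangement.

### Method

We write $h=fw$, where $w$ is the conjectured extremizer, and let $w$ move through its affine images $w_S$ while $f$ stays fixed. The integral $\int f^pw_S^p$ satisfies an eigenvalue equation for the Laplacian in $S$. The key fact is that a normalization of $\|T(fw_S)\|_*^N$ is a subsolution of the *same* equation, and a strict one unless $f$ is constant. A maximizer $f$ must then be constant.

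Testing the second variation after a centering is an idea of Frank and Lieb [9]. Using subcritical maximizers, which are automatically centered, is an idea of Hang and Wang [12]. Passing between affine and compact Grassmannians, as we do in Section 4, goes back to Drury [6].

## 2. Tools

We use the following known results. Unless it is a parameter of an extremizer, $c$ denotes a positive constant depending only on the dimensions and $\nu$.

**(A)** [2] $\|Th\|_{n+1}\le c\,\|h\|_{(n+1)/(k+1)}$. We do not need the value of $c$.

**(B)** [10] For $M\in GL(n)$,
$$\int_{G(n,k)}\phi(ML)\,D_L(M^{\mathsf T}M)^{-n/2}\,dL=|\det M|^{-k}\int_{G(n,k)}\phi(L)\,dL .$$

**(C)** Linear Blaschke–Petkantschin formulas [16, §§7.1–7.2]:
$$\int_{G(n,k)}\int_{L^\perp}\phi(\xi,L)\,|\xi|^k\,d\xi\,dL=c\int_{\mathbb R^n}\int_{G(\xi^\perp,k)}\phi(\xi,L)\,dL\,d\xi ,$$
and, for $k\le n-2$,
$$\int_{G(n,k)}\int_{L^\perp\times L^\perp}\phi(\xi,\eta)\,|\xi\wedge\eta|^k\,d\xi\,d\eta\,dL=c\int_{\mathbb R^{2n}}\phi .$$

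**(D)** [15, Lemma 3.1] The map $E\mapsto\tilde E$ sends the measure $\frac{\omega_{j+1}}{\omega_{n+1}}(1+|E|^2)^{-(n+1)/2}dE$ on $A(n,j)$ to Haar measure on $G(n+1,j+1)$. If $f(E)=(1+|E|^2)^{-(k+1)/2}\varphi(\tilde E)$ on $A(n,j)$, then
$$R_{j,k}f(E)=\frac{\omega_{k+1}}{\omega_{j+1}}\,(1+|E|^2)^{-(j+1)/2}\,\mathcal F_{j+1,k+1}\varphi(\tilde E).$$

We also use the beta integral

$$\int_{\mathbb R^l}(t+|z|^2)^{-a/2}\,dz=\frac{\omega_a}{\omega_{a-l}}\,t^{-(a-l)/2},\qquad a>l.\tag{2}$$

For $f_0(E)=(1+|E|^2)^{-(k+\nu)/2}$ on $A(n,j)$, it gives

$$R_{j,k}f_0(E)=\frac{\omega_{k+\nu}}{\omega_{j+\nu}}(1+|E|^2)^{-(j+\nu)/2},\qquad \|f_0\|_p^p=\frac{\omega_N}{\omega_{j+\nu}},\qquad \|R_{j,k}f_0\|_q=C\|f_0\|_p.\tag{3}$$

## 3. Proof of Theorem 3

In this section $j=0$, so $q=N/\nu$ and $\nu(q-1)=n$. Put $m=n-k$. Since $N\ge q$, we have $\|Th\|_q\le\|Th\|_*$. For $S\in\mathcal P_{n+1}$ define

$$w_S(x)=\gamma_S(x)^{-(k+\nu)/2},\qquad Z(S)=\int_{\mathbb R^n} w_S^p\,dx,\qquad d\sigma_S=Z(S)^{-1}w_S^p\,dx .$$

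Write $w=w_I$ and $\sigma=\sigma_I$. Completing the square shows that, up to positive multiples, the $w_S$ are exactly the functions $w\circ\Phi$ with $\Phi$ an affine bijection of $\mathbb R^n$. By (3), $\|Tw\|_*=C\|w\|_p$.

### 3.1 Invariance and compactness

**Lemma 4.**

1. *Replacing $h(x)$ by $h(Mx+b)$, with $M\in GL(n)$, multiplies both $\|Th\|_*$ and $\|h\|_p$ by $|\det M|^{-1/p}$.*
2. *$\|Th\|_*\le c\|h\|_p$.*
3. *For $p<r<\infty$, the operator $f\mapsto T(fw)$ is compact from $L^r(\sigma)$ to the space normed by $\|\cdot\|_*$.*

*Proof.* (1) Translations are clear, so let $b=0$. The map $M:L\to ML$ has Jacobian $J=D_L(M^{\mathsf T}M)^{1/2}$. The induced map $\mathbb R^n/L\to\mathbb R^n/ML$ has Jacobian $|\det M|/J$. Hence

$$\|T_L(h\circ M)\|_q^N=\bigl(J^{1-q}|\det M|^{-1}\bigr)^{\nu}\,\|T_{ML}h\|_q^N=J^{-n}|\det M|^{-\nu}\,\|T_{ML}h\|_q^N .$$

Integrate using (B), and note that $k+\nu=N/p$.

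(2) Let $h\ge0$ and $\|h\|_p=1$. Put $h_0=h^p$ and $h_1=h^{p(k+1)/(n+1)}$, so that $h=h_0^{(\nu-1)/N}h_1^{(n+1)/N}$. Hölder's inequality on each flat gives $(Th)^q\le (Th_0)^{(\nu-1)/\nu}(Th_1)^{(n+1)/\nu}$. Since $\int_{L^\perp}T_Lh_0=1$, Hölder's inequality on $L^\perp$ gives $\|T_Lh\|_q^N\le\int_{L^\perp}(T_Lh_1)^{n+1}$. Now use (A).

(3) Let $\|f\|_{L^r(\sigma)}\le1$. As $t\to\infty$, the restriction of $f$ to $\{|f|>t\}\cup\{|x|>t\}$ tends to zero in $L^p(\sigma)$, uniformly in $f$. By part (2), it suffices to show that $T$ maps $\{h:|h|\le t\,1_{\{|x|\le t\}}\}$ to a relatively compact set.

Any sequence in this set has a subsequence converging weakly in $L^2$. Let $h_i$ be the differences from the limit. Their Fourier transforms $\hat h_i$ tend to zero pointwise and are bounded in $L^2\cap L^\infty$. The Fourier transform of $T_Lh_i$ is $\hat h_i|_{L^\perp}$. By Plancherel's theorem, (C) and $0<k<n$,

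$$\|Th_i\|_2^2=c\int_{\mathbb R^n}|\hat h_i(\xi)|^2|\xi|^{-k}\,d\xi\longrightarrow0 .$$

The functions $Th_i$ are uniformly bounded and supported in $\{|E|\le t\}$. Hence $\|Th_i\|_*\to0$. ∎

### 3.2 Two kernels with the same eigenvalue

For a function $F$ on $\mathcal P_{n+1}$, let $\nabla F$ and $\Delta F$ be the gradient and Laplacian **at $X=0$** of $X\mapsto F(e^X)$. Here $X$ ranges over the traceless symmetric matrices, with inner product $\operatorname{tr}(XY)$. In formulas containing $\nabla$ or $\Delta$, undifferentiated terms are evaluated at $S=I$.

For positive functions, $\Delta F/F=\Delta\log F+|\nabla\log F|^2$. Consequently, for real $\kappa$,

$$\frac{\Delta(F_1^\kappa F_2^{1-\kappa})}{F_1^\kappa F_2^{1-\kappa}}=\kappa\frac{\Delta F_1}{F_1}+(1-\kappa)\frac{\Delta F_2}{F_2}+\kappa(\kappa-1)\Bigl|\nabla\log\frac{F_1}{F_2}\Bigr|^2.\tag{4}$$

For a $k$-flat $E$ and a point $x\in E$, define

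$$K_S(x,E)=w_S(x)\,\gamma_S(E)^{-n/2}.$$

The next lemma is an instance of the classical fact that products of powers of nested minors are eigenfunctions of the invariant Laplacian (Selberg's power functions). What we need is that the two eigenvalues agree.

**Lemma 5.** *Let $\lambda=\dfrac{nN(\nu-1)}{4(n+1)}$. For all $x\in E$,*

$$\Delta\bigl(w_S(x)^p\bigr)=\lambda\,w(x)^p,\qquad \Delta K_S(x,E)=\lambda\,K_I(x,E).$$

*Proof.* Let $V\subset\mathbb R^{n+1}$ have dimension $v$ and orthogonal projection $P_V$. In blocks with respect to $V\oplus V^\perp$,

$$\log D_V(e^X)=\operatorname{tr}X_{11}+\tfrac12\operatorname{tr}(X_{12}X_{21})+O(|X|^3).$$

Hence

$$\nabla\log D_V=\Pi_V:=P_V-\frac{v}{n+1}I,\qquad \Delta\log D_V=\frac{v(n+1-v)}2 .$$

Write $P_{\tilde x}$ and $\Pi_{\tilde x}$ when $V=\mathbb R\tilde x$. Because $\tilde x\in\tilde E$,

$$|\Pi_{\tilde x}|^2=\frac n{n+1},\qquad\langle\Pi_{\tilde x},\Pi_{\tilde E}\rangle=\frac m{n+1},\qquad|\Pi_{\tilde E}|^2=\frac{(k+1)m}{n+1}.$$

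For $w_S^p=\gamma_S(x)^{-N/2}$ we obtain $4\Delta (w_S^p)/w^p=N^2\frac n{n+1}-Nn=4\lambda$. With $\kappa=k+\nu$, and using $k+1=n+1-m$, we obtain

$$\begin{aligned}\frac{4\Delta K_S}{K_I}&=|\kappa\Pi_{\tilde x}+n\Pi_{\tilde E}|^2-\kappa n-n(k+1)m\\&=\frac n{n+1}\bigl[\kappa^2+2\kappa m-(n+1)\kappa-(k+1)m\bigr]\\&=\frac n{n+1}(\kappa+m)(\kappa+m-n-1).\end{aligned}$$

Since $\kappa+m=N$, this equals $4\lambda$. ∎

*Differentiation under integrals.* The ratios $w_S/w$ and $K_S/K_I$ are smooth positive functions of $S$ and of the flag $\mathbb R\tilde x\subset\tilde E$, which lies in a compact manifold. Near $S=I$, these ratios, their reciprocals and their $S$-derivatives of any fixed order are therefore bounded uniformly in $(x,E)$. This property of the ratio $F_S/F_I$ is inherited by products of powers, and by integrals against positive measures whose value at $I$ is finite and positive. This justifies every differentiation under an integral sign below.

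### 3.3 A rigidity lemma

**Lemma 6.** *Let $0\le h\in L^p(\mathbb R^n)$, and suppose that the matrix identity*

$$\int_E h(x)P_{\tilde x}\,dx=\frac{Th(E)}{Tw(E)}\int_E w(x)P_{\tilde x}\,dx\tag{5}$$

*holds for almost every $E\in A(n,k)$. Then $h$ is a multiple of $w$.*

*Proof.* Put $u=h/(1+|x|^2)$. The first column of $P_{\tilde x}$ is $(1,x)/(1+|x|^2)$. Take its component in $L$ and its first entry in (5). Since $w(y+z)$ is even in $z\in L$, and by (2), we get for almost every $E=L+y$

$$\int_L u(y+z)\,z\,dz=0,\qquad (1+|y|^2)\,Tu(E)=\frac{\nu}{k+\nu}\,Th(E).\tag{6}$$

*Step 1: $T$ is injective on $L^p$.* This is known; we include the argument because Step 2 repeats it. For $\phi\in C_c^\infty(\mathbb R^n\setminus\{0\})$ let

$$g(L+y)=\int_{L^\perp}e^{i\langle\xi,y\rangle}\phi(\xi)|\xi|^k\,d\xi .$$

This function decays rapidly in $y$, uniformly in $L$. If $v\in L^p$, then $T|v|\in L^q$ by Lemma 4, so Fubini's theorem and (C) give

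$$\int_{A(n,k)}Tv\cdot g\,dE=c\int_{\mathbb R^n}v(x)\int_{\mathbb R^n}e^{i\langle\xi,x\rangle}\phi(\xi)\,d\xi\,dx .$$

If $Tv=0$, then $\hat v$ is supported at the origin. So $v$ is a polynomial in $L^p$, and $v=0$.

*Step 2: $u$ is radial.* Let $\Omega$ be an antisymmetric $n\times n$ matrix. Take the inner product of the first identity in (6) with the vector

$$\int_{L^\perp}e^{i\langle\xi,y\rangle}\phi(\xi)|\xi|^k\,P_L\Omega\xi\,d\xi\in L,$$

and integrate over $A(n,k)$. Fubini's theorem applies as in Step 1, because $|x|u\le h$. The mean of $P_L$ over $G(\xi^\perp,k)$ is $\frac k{n-1}P_{\xi^\perp}$, and $\Omega\xi\in\xi^\perp$. Thus (C) and an integration by parts give

$$0=\int u(x)\int e^{i\langle\xi,x\rangle}\phi(\xi)\langle x,\Omega\xi\rangle\,d\xi\,dx=i\int u(x)\int e^{i\langle\xi,x\rangle}\,\partial_{\Omega\xi}\phi(\xi)\,d\xi\,dx .$$

Every infinitesimal rotation therefore annihilates $\hat u$ away from the origin. For $\vartheta\in SO(n)$, the function $u-u\circ\vartheta$ is then a polynomial in $L^p$, hence zero. So $u(x)=u_0(|x|^2)$ for some $u_0\ge0$.

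*Step 3.* For $t>0$ put

$$\tau(t)=\int_{\mathbb R^k}u_0(t+|z|^2)\,dz,\qquad \psi(t)=\int_{\mathbb R^k}u_0(t+|z|^2)\,|z|^2\,dz .$$

With $t=|E|^2$ we have $Tu=\tau$ and $Th=(1+t)\tau+\psi$, so $\psi$ is finite almost everywhere. Polar coordinates and Tonelli's theorem give $\psi(t)=\frac k2\int_t^\infty\tau$. Hence $\psi$ is locally absolutely continuous on $(0,\infty)$.

The second identity in (6) says that $k(1+t)\tau=\nu\psi$, that is, $-2(1+t)\psi'=\nu\psi$. Thus $Th=(1+\nu/k)\psi$ is a multiple of $(1+t)^{-\nu/2}$, and so of $Tw$. Step 1 finishes the proof. ∎

### 3.4 The key differential inequality

**Proposition 7.** *Let $0\le f\in L^p(\sigma)$ be nonzero, and put*

$$Q(S)=\|T(fw_S)\|_*^N\;Z(S)^{1-k-\nu}.$$

*Then $\Delta Q\ge\lambda Q(I)$, and the inequality is strict unless $f$ is constant.*

*Proof.* We first write $Q$ in terms of the kernel $K_S$ alone. Abbreviate $D_L=D_L(S)$, viewing $L\subset\mathbb R^n$ as a subspace of $\mathbb R\oplus\mathbb R^n$. Put $s=s(S)=\min_x\gamma_S(x)$.

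For $E=L+y$, the number $\gamma_S(E)$ is the Gram determinant, with respect to $S$, of $\tilde y$ and an orthonormal basis of $L$. Therefore

$$\min_{x\in E}\gamma_S(x)=\gamma_S(E)/D_L .$$

The same identity for $E=\mathbb R^n$ gives $D_{\mathbb R^n}=1/s$. As a function of $y\in L^\perp$, the quantity $\gamma_S(L+y)/D_L$ is a quadratic polynomial with minimum $s$. Its quadratic part is a Schur complement, with determinant $D_{\mathbb R^n}/D_L=1/(sD_L)$. Three applications of (2) now give

$$\begin{gathered}Tw_S(E)=c\,D_L^{(\nu-1)/2}\gamma_S(E)^{-\nu/2},\qquad Z(S)=c\,s^{(1-\nu)/2},\\ \int_{L^\perp}\gamma_S(L+y)^{-N/2}\,dy=c\,D_L^{(1-N)/2}\,s^{(1-k-\nu)/2}.\end{gathered}\tag{7}$$

Define

$$a_S(E)=\int_E f(x)K_S(x,E)\,dx,\qquad b_S(E)=\int_E K_S(x,E)\,dx,$$

$$W_S(L)=\int_{L^\perp}\bigl(a_S^q\,b_S^{1-q}\bigr)(L+y)\,dy,\qquad Y_S(L)=\int_{L^\perp}b_S(L+y)\,dy .$$

In the product $a_S^qb_S^{1-q}=T(fw_S)^q\,(Tw_S)^{1-q}\,\gamma_S(E)^{-n/2}$, the powers of $\gamma_S(E)$ cancel by (7) and $\nu(q-1)=n$. Hence

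$$W_S^\nu=c\,D_L^{-n(\nu-1)/2}\,\|T_L(fw_S)\|_q^N,\qquad Y_S=c\,D_L^{-n/2}\,s^{(1-k-\nu)/2}.$$

In $W_S^\nu Y_S^{1-\nu}$ the powers of $D_L$ cancel as well, and we obtain

$$Q(S)=c\int_{G(n,k)}W_S^\nu\,Y_S^{1-\nu}\,dL.\tag{8}$$

If $a_I(E)=0$, then $a_S(E)=0$ for all $S$, and the same holds for $W_S(L)$. Such flats contribute nothing to $W_S$, and such directions contribute nothing to (8). We omit them from those integrals.

By Lemma 5, $\Delta a=\lambda a$, $\Delta b=\lambda b$ and $\Delta Y=\lambda Y$. Formula (4) with $\kappa=q$ gives

$$\Delta W-\lambda W=q(q-1)\int_{L^\perp}a^qb^{1-q}\,\Bigl|\nabla\log\frac ab\Bigr|^2\,dy\ \ge\ 0 .$$

Since $\nu\ge1$, formula (4) with $\kappa=\nu$ gives

$$\Delta(W^\nu Y^{1-\nu})-\lambda W^\nu Y^{1-\nu}\ \ge\ \nu\,(W/Y)^{\nu-1}(\Delta W-\lambda W).$$

By (8), $\Delta Q\ge\lambda Q$.

If equality holds, then $\nabla(a/b)=0$ for almost every $E$; this is trivially true where $a_I(E)=0$. Now $a_S/b_S=T(fw_S)/Tw_S$ and $\nabla w_S=-\frac{k+\nu}2\,w\,\Pi_{\tilde x}$. So $\nabla(a/b)=0$ is exactly (5) for $h=fw$. By Lemma 6, $f$ is constant. ∎

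### 3.5 The maximum principle

For $p\le r<\infty$ let

$$\Lambda_r=\sup_{f\ne0}\frac{\|T(fw)\|_*}{\|w\|_p\,\|f\|_{L^r(\sigma)}}.$$

This is finite by Lemma 4, and $\Lambda_p$ is the best constant in Theorem 3.

**Lemma 8.** *Suppose that $f\ge0$ attains $\Lambda_r$, and put $Z_f(S)=\int f^rw_S^p\,dx$. If*

$$\nabla\log Z_f=\nabla\log Z,\tag{9}$$

*then $f$ is constant. If $r>p$, then (9) holds automatically.*

*Proof.* Since $w_S$ is a multiple of an affine image of $w$, Lemma 4(1) gives

$$\|T(fw_S)\|_*\le\Lambda_r\,\|w_S\|_p\,\|f\|_{L^r(\sigma_S)}$$

for every $S$, with equality at $S=I$. As $\|w_S\|_p^N=Z(S)^{k+\nu}$, this says that

$$\Psi(S)=\log\frac{Q(S)}{Z(S)}-\frac Nr\log\frac{Z_f(S)}{Z(S)}$$

has a maximum at $I$. Hence

$$\nabla\log\frac QZ=\frac Nr\,\nabla\log\frac{Z_f}Z,\qquad \Delta\Psi\le0.\tag{10}$$

Assume (9). By (10), the functions $\log Q$, $\log Z_f$ and $\log Z$ have the same gradient. By Lemma 5, $\Delta Z=\lambda Z$ and $\Delta Z_f=\lambda Z_f$. It follows that

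$$0\ge\Delta\Psi=\frac{\Delta Q}{Q}-\lambda .$$

Proposition 7 shows that $f$ is constant.

For the last assertion, insert $fw_S/w$ in the definition of $\Lambda_r$. The function

$$S\longmapsto\log\|T(fw_S)\|_*^N-\frac Nr\log\int f^r(w_S/w)^r\,w^p\,dx$$

has a maximum at $I$. Therefore

$$\nabla\log\|T(fw_S)\|_*^N=\frac N{Z_f}\int f^rw^p\,\nabla\log w_S\,dx=\frac Np\,\nabla\log Z_f .$$

Since $N/p=k+\nu$, this reads $\nabla\log(Q/Z)=\frac Np\nabla\log(Z_f/Z)$. For $r>p$, comparison with (10) gives (9). ∎

**The inequality in Theorem 3.** For $r>p$, the supremum $\Lambda_r$ is attained, by Lemma 4(3) and reflexivity of $L^r$. Replacing a maximizer by its absolute value, we may take it nonnegative. It is constant by Lemma 8, so $\Lambda_r=\|Tw\|_*/\|w\|_p=C$. Letting $r\downarrow p$ gives $\|T(fw)\|_*\le C\|fw\|_p$ for bounded $f$. Monotone convergence and $|Th|\le T|h|$ give the general case.

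**The equality cases.** Each $w_S$ gives equality, by Lemma 4(1). Conversely, let $h\ge0$ be an extremizer with $\|h\|_p=1$, and put $d\mu=h^pdx$. We arrange (9) by a maximum likelihood normalization, as in [13]. With $\zeta=\tilde x/|\tilde x|$, formula (7) gives

$$\ell(S):=\int\log\frac{d\sigma_S}{d\sigma}\,d\mu=-\frac N2\int\log\langle S\zeta,\zeta\rangle\,d\mu+\frac{\nu-1}2\log s(S).$$

We claim that the continuous function $\ell$ attains its maximum on $\mathcal P_{n+1}$. Fix $0<\varepsilon<1/N$. By absolute continuity there is $\eta\in(0,1)$ such that $\mu\{|\langle\zeta,v\rangle|<\eta\}\le\varepsilon$ for every unit vector $v$.

Let $\rho\ge1$ be the largest eigenvalue of $S$. Then $\langle S\zeta,\zeta\rangle\ge\rho\eta^2$ outside a set of $\mu$-measure at most $\varepsilon$, and $\langle S\zeta,\zeta\rangle\ge\rho^{-n}$ everywhere. Also $s(S)\le\gamma_S(0)\le\rho$. Hence

$$2\ell(S)\le-(n+1)(1-N\varepsilon)\log\rho-2N\log\eta .$$

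The right side tends to $-\infty$ as $\rho\to\infty$, which proves the claim.

The measures $\sigma_S$ form a single orbit of the affine group. After replacing $h$ by a normalized affine image, we may therefore assume that $\ell$ is maximal at $I$. The equation $\nabla\ell=0$ is then (9), with $f=h/w$ and $r=p$. By Lemma 8, $h$ is a multiple of $w$. Undoing the affine map completes the proof of Theorem 3. ∎

## 4. Proof of Theorems 1 and 2

### 4.1 Symmetries

Translations and dilations preserve the ratio $\|R_{j,k}f\|_q/\|f\|_p$. By (3), the functions listed in Theorem 1 for $\nu>1$ give equality.

For $\varphi$ on $G(n,j)$ and $M\in GL(n)$, put $\varphi^M(U)=\varphi(MU)\,D_U(M^{\mathsf T}M)^{-k/2}$. Applying (B) to the map $M:L\to ML$ gives

$$\mathcal F_{j,k}(\varphi^M)(L)=D_L(M^{\mathsf T}M)^{-j/2}\,\mathcal F_{j,k}\varphi(ML).\tag{11}$$

By (B) again, $\varphi\mapsto\varphi^M$ multiplies both norms in Theorem 2 by $|\det M|^{-jk/n}$. It also replaces the measure $\varphi^{n/k}dU$ by a multiple of its image under $M^{-1}$. The functions listed in Theorem 2 are the images of the positive constants under these maps, so they give equality.

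If $\nu=1$ and $f,\varphi$ are related as in (D), then

$$\frac{\|R_{j,k}f\|_q}{\|f\|_p}=C\,\frac{\|\mathcal F_{j+1,k+1}\varphi\|_q}{\|\varphi\|_p}.$$

Thus **Theorem 1 for $(n,j,k)$ and $\nu=1$ is equivalent to Theorem 2 for $(n+1,j+1,k+1)$**, including the equality cases. It remains to prove the inequality and the necessity of the equality conditions in Theorem 1. We use induction on $j$.

### 4.2 The case $j=0$

We have $\|Th\|_q\le\|Th\|_*\le C\|h\|_p$. For $\nu=1$ the first two norms coincide. For $\nu>1$ they are equal only if $\|T_Lh\|_q$ is independent of $L$.

By (7), $\|T_Lw_S\|_q^N$ is proportional to $D_L(S)^{-n/2}$. Comparing subspaces spanned by eigenvectors shows that this is independent of $L$ only if the restriction of the form $S$ to $\mathbb R^n$ is scalar. In that case $\gamma_S(x)$ is a multiple of $t+|x-x_0|^2$, as required.

### 4.3 The inequality for $j\ge1$

By induction, Theorem 2 holds for $(n,j,k)$. Let $f\ge0$ and $\|f\|_p=1$. For $U\in G(n,j)$ put $f_U(x)=f(U+x)$, $x\in U^\perp$. Then $\alpha(U)=\|f_U\|_p^p$ is a probability density on $G(n,j)$. For $U\subset L\in G(n,k)$ put

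$$g_{U,L}(y)=\int_{L\cap U^\perp}f_U(y+z)\,dz,\qquad y\in L^\perp .$$

Apply Theorem 3 in $U^\perp$, with $(n,k,\nu)$ replaced by $(n-j,\,k-j,\,\nu+j)$. This replacement leaves $N$, $p$, $q$ and $C$ unchanged. We may therefore write

$$\|g_{U,L}\|_q=C\,\alpha(U)^{1/p}\,\theta(U,L)^{1/N},\qquad\text{where}\quad\int_{\{L\supset U\}}\theta(U,L)\,dL\le1 .$$

Here we set $\theta=1$ if $\alpha(U)=0$.

Let $\beta$ be any probability density on $G(n,k)$, and let $\iint$ denote the Haar average over flags $U\subset L$. Note that $1-1/q=(n-j)/N$. Minkowski's inequality gives

$$\begin{aligned}\int\beta(L)^{1-1/q}\,\|R_{j,k}f(L+\cdot)\|_{L^q(L^\perp)}\,dL&\le C\iint\alpha^{\frac{k+\nu}N}\beta^{\frac{n-j}N}\theta^{\frac1N}\\&=C\iint\Bigl(\alpha^{\frac kn}\beta^{\frac{n-j}n}\Bigr)^{\frac nN}(\alpha\theta)^{\frac1N}\,\alpha^{\frac{\nu-1}N}.\end{aligned}\tag{12}$$

By Hölder's inequality and Theorem 2,

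$$\iint\alpha^{k/n}\beta^{(n-j)/n}\le\|\mathcal F_{j,k}(\alpha^{k/n})\|_{n/j}\le1.\tag{13}$$

Also $\iint\alpha\theta\le1$ and $\iint\alpha=1$. The exponents $\frac nN,\frac1N,\frac{\nu-1}N$ are nonnegative and sum to one. By Hölder's inequality, (12) is at most $C$. Taking the supremum over $\beta$ gives $\|R_{j,k}f\|_q\le C$.

### 4.4 Equality for $j\ge1$

**Lemma 9.** *Let $1\le j<k\le n$. If measurable functions satisfy $\phi(U)=\psi(L)$ for almost every flag $U\subset L$ of dimensions $j$ and $k$ in $\mathbb R^n$, then they are constant.*

*Proof.* Let $U_0\subset L_0$ be spanned by the first $j$ and $k$ coordinate vectors. Consider the function $\vartheta\mapsto\phi(\vartheta U_0)=\psi(\vartheta L_0)$ on $SO(n)$. Up to null sets, it is invariant under right multiplication by any rotation preserving $U_0$ or $L_0$. Every rotation in a plane $\operatorname{span}(e_i,e_{i+1})$ preserves one of these subspaces, and such rotations generate $SO(n)$. ∎

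Let $f\ge0$ be an extremizer with $\|f\|_p=1$, and choose $\beta$ so that the left side of (12) equals $C$. All inequalities in Section 4.3 are then equalities. By (13) and the equality case of Theorem 2, $\alpha(U)$ is a multiple of $D_U(S_0)^{-n/2}$ for some $S_0\in\mathcal P_n$. In particular $\alpha>0$.

*Reduction to $\alpha=\beta=\theta=1$.* If $\nu>1$, equality in Hölder's inequality gives $\alpha^{k/n}\beta^{(n-j)/n}=\alpha\theta=\alpha$. Hence $\theta=1$ and $\beta(L)^{n-j}=\alpha(U)^{n-k}$. By Lemma 9, $\alpha=\beta=1$.

If $\nu=1$, pass to $\varphi$ by (D) and apply the symmetry $\varphi\mapsto\varphi^M$ with $M=1\oplus S_0^{-1/2}$. This preserves both extremality and the family listed in Theorem 1. It replaces the measure $f^pdE$ by its image under $E\mapsto S_0^{1/2}E$. By (B), the new extremizer has $\alpha=1$. Choose $\beta$ anew for this extremizer. Equality in (13) gives $\beta=1$, and equality in Hölder's inequality gives $\theta=1$.

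*The functions $f_U$.* Since $\theta=1$, almost every $f_U$ is an extremizer in Theorem 3 whose marginals all have the same $L^q$ norm. By Section 4.2,

$$f_U(x)=c(U)\bigl(t(U)+|x-b(U)|^2\bigr)^{-(k+\nu)/2},\qquad b(U)\in U^\perp .$$

The parameters are measurable in $U$. Indeed, the probability density $f_U^p$ has a finite first moment because $\nu+j>1$. Its mean is $b(U)$, and its mean distance from $b(U)$ determines $t(U)$.

By (2), $g_{U,L}(y)$ is a positive multiple of

$$\bigl(t(U)+|y-P_{L^\perp}b(U)|^2\bigr)^{-(j+\nu)/2}.$$

Since $q>1$, equality in Minkowski's inequality forces $g_{U,L}$ to be proportional to $R_{j,k}f(L+\cdot)$ for almost every flag. So $t(U)$ and $P_{L^\perp}b(U)$ agree almost everywhere with functions of $L$ alone. By Lemma 9, $t(U)$ is constant. Since $\alpha=1$, so is $c(U)$.

*The flats $U+b(U)$ have a common point.* By (C), for almost every $\xi$ and almost every flag $U\subset L\subset\xi^\perp$, the number $\langle b(U),\xi\rangle$ depends only on $L$ and $\xi$. Lemma 9, applied in $\xi^\perp$, shows that it equals a measurable function $\chi(\xi)$ of $\xi$ alone. By (C) again, for almost every $U$ we have $\chi=\langle b(U),\cdot\rangle$ almost everywhere on $U^\perp$.

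Since $j\le n-2$, the second formula in (C) gives $\chi(\xi+\eta)=\chi(\xi)+\chi(\eta)$ for almost every $(\xi,\eta)\in\mathbb R^{2n}$. A measurable function satisfying Cauchy's equation almost everywhere agrees almost everywhere with a linear function. So $\chi=\langle x_0,\cdot\rangle$ for some $x_0$, and $b(U)=P_{U^\perp}x_0$. Therefore

$$f(E)=c\,\bigl(t+\operatorname{dist}(x_0,E)^2\bigr)^{-(k+\nu)/2}.$$

For $\nu=1$ this is a multiple of $\gamma_S(E)^{-(k+1)/2}$, where $\gamma_S(x)$ is proportional to $t+|x-x_0|^2$. This completes the induction and the proofs of Theorems 1 and 2. ∎

## 5. Probabilistic consequences

**Corollary 10 (intersections of random subspaces).** *Let $1\le j<k<n$. Let $L_1\in G(n,k)$ be random with density $g\in L^{n/(n-j)}$, and let $L_2$ be independent of $L_1$ and uniform in $G(n,n-k+j)$. Then $L_1\cap L_2$ has a density $\varrho$ on $G(n,j)$, and*

$$\|\varrho\|_{n/(n-k)}\le\|g\|_{n/(n-j)} .$$

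*Equality holds if and only if $g(L)$ is proportional to $D_L(S)^{-(n-j)/2}$ for some $S\in\mathcal P_n$.*

*Proof.* Given $L_1$, the intersection is uniform in $G(L_1,j)$. Hence, for $\varphi\ge0$,

$$\mathbb E\,\varphi(L_1\cap L_2)=\int g\,\mathcal F_{j,k}\varphi\le\|g\|_{n/(n-j)}\|\varphi\|_{n/k}.$$

Duality gives the density and the bound. Equality holds exactly when $g$ is proportional to $(\mathcal F_{j,k}\varphi)^{(n-j)/j}$ for an extremizer $\varphi$ of Theorem 2. Now use (11). ∎

Theorem 3 can also be read as an entropy inequality. For a random vector $X$ with density $h$, let $\mathsf h_p(X)=\frac1{1-p}\log\int h^p$ be its Rényi entropy. With $m=n-k$, Theorem 3 states that

$$\int_{G(n,m)}e^{-n\,\mathsf h_q(P_FX)}\,dF\le C^N e^{-m\,\mathsf h_p(X)} .$$

For $h\in L^p$, equality holds exactly for the multivariate Student laws with $\nu$ degrees of freedom. This is a counterpart, for entropies of order $1<q\le n+1$, of the affine quermassintegral inequality of Milman and Yehudayoff [14]. Their inequality for convex bodies has the same form with entropies of order zero.
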